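# Perturbed Dephasing and Hadamard Channels: Exact Quantum Capacity and a New Genie-Aided Outer Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantum capacity of a degradable channel has a single-letter formula, but an arbitrarily small perturbation can destroy degradability. Recent work shows that the formula remains exact near the noiseless channel. We ask whether it remains exact near a *noisy* degradable channel, and we settle this question for dephasing channels in every dimension. The formula holds throughout a neighborhood of the channel $\rho\mapsto C\circ\rho$ if and only if no entry of $C$ vanishes. The positive half extends to nondegenerate Hadamard channels, however strong their noise. The proof uses a new outer bound, built from a *genie* who observes a noisy measurement of the channel output. For qubit Pauli channels, the same bound gives a closed-form condition under which hashing achieves the capacity.

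## I. Introduction

The coding theorem of Lloyd, Shor and Devetak [1]–[3] expresses the quantum capacity as a limit of coherent informations over blocks of growing length. Devetak and Shor [4] showed that blocks of length one suffice for degradable channels, of which dephasing is the basic example. No device, however, suffers from dephasing alone. Does the single-letter formula survive a small amount of arbitrary additional noise, or can long entangled codes exploit that noise? In this paper, we show that the formula survives every sufficiently small perturbation of a dephasing channel exactly when the dephasing erases no coherence completely.

Long codes do beat the single-letter formula for some channels [5], including some Pauli channels with one dominant error [6]. Near a degradable channel their gain is small [7], [8], but the bounds that show this leave a nonzero gap. Two recent papers [9], [10] close the gap for low-noise channels, that is, near the identity. To our knowledge, the question has remained open around general noisy dephasing channels.

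Our converse resembles an argument that Annapureddy and Veeravalli [11] used for the Gaussian interference channel; see also [12], [13]. They introduce a noisy side signal, supplied by a genie, and impose two conditions on its noise. The genie is *useful* if its signal dominates what leaks to the unintended receiver. It is *smart* if it adds nothing to what the intended receiver already has. The conditions pull in opposite directions, and the capacity is determined whenever both can be met. For a quantum channel, the unintended receiver is the environment. Our genie measures the channel output and adds classical noise to the result. Because its signal is classical, both conditions pass from one channel use to arbitrary entangled inputs.

The main result is Theorem 4, the characterization for dephasing channels. Its positive half follows from Theorem 3, which covers Hadamard channels. Theorem 2 gives an explicit capacity result for Pauli channels. We do not settle the question for all degradable channels.

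### A. Notation and Organization

All spaces are finite dimensional, and $\log$ has base two. We write $H$ for the Shannon and von Neumann entropies, $H_2$ for the binary entropy, and $D$ for the relative entropy. Inverses and logarithms of states are taken on their supports, and identity factors are often omitted. For a POVM $\{M_x\}$ and a real function $h$, we put $M(h)=\sum_x h(x)M_x$.

For a state $\tau$ and a Hermitian $Y$ supported on the support of $\tau$, we use the quadratic form [14]

$$\chi_\tau(Y)=\operatorname{tr}\big(\tau^{-1/2}Y\tau^{-1/2}Y\big)=\sum_{a,b}\frac{|Y_{ab}|^2}{\sqrt{\tau_a\tau_b}},$$

where the entries refer to an eigenbasis of $\tau$. For a probability vector $\gamma$, this reads $\chi_\gamma(y)=\sum_z y(z)^2/\gamma(z)$.

Section II defines the model, Section III collects preliminary inequalities, and Section IV reviews existing bounds. Section V proves the outer bound. We apply it to Pauli channels in Section VI, and to Hadamard and dephasing channels in Section VII. Section VIII concludes.

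## II. Channel Model

A channel $\mathcal N$ from $A$ to $B$ is specified by an isometry $V:A\to B\otimes E$. An input $\rho$ gives the states $\rho_B=\mathcal N(\rho)$ and $\rho_E=\mathcal N^c(\rho)$, the marginals of $V\rho V^\dagger$. The coherent information is $I_c(\rho)=H(\rho_B)-H(\rho_E)$, and $Q^{(1)}(\mathcal N)=\max_\rho I_c(\rho)$.

An $(n,K)$ code consists of a state on $R\otimes A^{\otimes n}$, with $\dim R=K$, and a decoding channel on $B^{\otimes n}$. Its fidelity $F$ is the overlap of the decoded state with a maximally entangled state of rank $K$. The capacity $Q$ is the supremum of the rates $\frac1n\log K$ at which $F\to1$ is possible. By [1]–[3],

$$Q(\mathcal N)=\sup_n \tfrac1n Q^{(1)}(\mathcal N^{\otimes n}).\tag{1}$$

**Definition 1.** A channel from $A$ to $B$ is *stable* if $Q=Q^{(1)}$ for every channel from $A$ to $B$ in some neighborhood of it.

For a full-rank input $\sigma$, define $L=I\otimes\log\sigma_E-\log\sigma_B\otimes I$. We call $\sigma$ *stationary* if

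$$V^\dagger LV=I_c(\sigma)\,I.\tag{2}$$

The derivative of $I_c$ at $\sigma$ in a traceless direction $X$ is $\operatorname{tr}(XV^\dagger LV)$. Hence every full-rank maximizer of $I_c$ is stationary.

A *Hadamard channel* [15] has $B=\mathbb C^m$ and

$$V=\sum_{k=1}^m \big(|k\rangle\otimes|\xi_k\rangle\big)\langle a_k|,\tag{3}$$

where the $\xi_k$ are unit vectors, the $a_k$ are nonzero, and $\sum_k|a_k\rangle\langle a_k|=I$. When $|a_k\rangle=|k\rangle$, we obtain the *dephasing channel* $\mathcal D_C(\rho)=C\circ\rho$, the entrywise product with $C_{kl}=\langle\xi_l|\xi_k\rangle$. Every positive semidefinite $C$ with unit diagonal arises in this way. We assume $\dim A\ge2$ throughout.

## III. Mathematical Preliminaries

We begin with three properties of the form $\chi$.

**Lemma 1.**

1. If $\operatorname{tr}Y=0$, then $\chi_\tau(c\tau+Y)=c^2+\chi_\tau(Y)$ for real $c$.
2. If $\tau_j\to\tau$, $Y_j\to Y$ and $-c\tau_j\le Y_j\le c\tau_j$ for a fixed $c$, then $\chi_{\tau_j}(Y_j)\to\chi_\tau(Y)$.
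3. Let $\xi_1,\dots,\xi_m$ be pairwise nonorthogonal unit vectors, let $\pi$ be a positive probability vector, and let $\tau=\sum_k\pi_k|\xi_k\rangle\langle\xi_k|$. There is an $\eta<1$ such that
$$\chi_\tau\Big(\sum_k y_k|\xi_k\rangle\langle\xi_k|\Big)\le\eta\,\chi_\pi(y)\quad\text{whenever }\sum_k y_k=0.$$

*Proof.* Claim 1 follows by expanding the square.

For Claim 2, write $Y_j=\tau_j^{1/2}O_j\tau_j^{1/2}$ with $\|O_j\|\le c$. Then $\chi_{\tau_j}(Y_j)=\operatorname{tr}(\tau_j^{1/2}O_j\tau_j^{1/2}O_j)$. Along any subsequence on which $O_j\to O$, we have $Y=\tau^{1/2}O\tau^{1/2}$, and the trace converges to $\chi_\tau(Y)$.

For Claim 3, put $f_k=y_k/\pi_k$ and $w_{kl}=\pi_k\pi_l|\langle\xi_k|\tau^{-1/2}|\xi_l\rangle|^2$. Since $\sum_l w_{kl}=\pi_k$,

$$\chi_\pi(y)-\chi_\tau\Big(\sum_k y_k|\xi_k\rangle\langle\xi_k|\Big)=\tfrac12\sum_{k,l}w_{kl}(f_k-f_l)^2 .$$

Suppose the graph with edges $w_{kl}>0$ were disconnected. The vectors $\tau^{-1/4}\xi_k$ would then split into two families with orthogonal spans. Both spans are invariant under $\tau^{1/2}=\sum_k\pi_k\tau^{-1/4}|\xi_k\rangle\langle\xi_k|\tau^{-1/4}$, and hence under $\tau^{1/4}$. So the $\xi_k$ would also split into orthogonal families, a contradiction. The difference above is therefore positive for every nonzero $y$ with zero sum, and compactness gives $\eta$. ∎

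Next, let $\{P_x\}$ be a POVM and $T(z|x)$ a stochastic matrix. For $\varphi\ge0$, define

$$g(x)=\sum_zT(z|x)\varphi(z),\qquad h(x)=\Big(\sum_zT(z|x)\varphi(z)^2\Big)^{1/2}.\tag{4}$$

The operator Jensen inequality gives $P(1/g)\ge P(g)^{-1}$. We need it to reverse when $g$ is replaced by the larger function $h$ on the left:

$$P(1/h)\le P(g)^{-1}\quad\text{for all }\varphi>0.\tag{5}$$

**Lemma 2.** Inequality (5) holds in each of the following cases.

1. $P$ is any POVM with $m$ outcomes, and $T(z|x)=(1-s)/m+s\delta_{zx}$ with $s=1/(4m)$.
2. $T$ is a fixed $m\times m$ stochastic matrix with positive entries, and $P$ is close enough to the measurement $P^0$ of an orthonormal basis of $\mathbb C^m$.
3. $P_\pm=(I\pm\lambda\Sigma)/2$ for a Pauli matrix $\Sigma$ and $|\lambda|\le1$, and $T(z|x)=(1+szx)/2$ for $x,z\in\{\pm1\}$. Here $s\in[0,1]$ is chosen so that $\lambda^2s^2=\theta(\lambda)$, with $s=0$ if $\lambda=0$, and
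$$\theta(\lambda)=\tfrac12\Big(3-\lambda^2-\sqrt{(1-\lambda^2)(9-\lambda^2)}\Big).\tag{6}$$

*Proof.* By homogeneity, assume that the arithmetic mean of $\varphi$ is one.

*Case 1.* Write $\varphi=1+f$, let $\kappa$ be the mean of $f^2$, and put $a=sf(x)$. Then $|a|\le1/4$ and $a^2\le s^2m\kappa\le\kappa/16$. Also $g=1+a$ and $h^2\ge1+2a+(1-s)\kappa$. Therefore

$$h^2(1-a)^2\ge1-3a^2+2a^3+(1-s)(1-a)^2\kappa\ge1-\tfrac72a^2+\tfrac{27}{64}\kappa\ge1 .$$

Thus $1/h\le2-g$, and $P(1/h)\le2I-P(g)\le P(g)^{-1}$.

*Case 2.* The normalized $\varphi\ge0$ form a compact convex set, on which $g$ and $h$ are bounded away from zero. So $\Delta_P(\varphi)=P(g)^{-1}-P(1/h)$ is smooth jointly in $P$ and $\varphi$. For every POVM $P$, both $\Delta_P$ and its first derivative vanish at $\varphi=1$. Taylor's theorem gives

$$\|\Delta_P(\varphi)-\Delta_{P^0}(\varphi)\|\le o(1)\,\|\varphi-1\|^2\quad\text{as }P\to P^0,$$

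uniformly in $\varphi$. Now $\Delta_{P^0}=P^0(1/g-1/h)$, and $h^2-g^2$ is the variance of $\varphi$ under $T(\cdot|x)$. Since $T$ has positive entries, $\Delta_{P^0}(\varphi)\ge c\|\varphi-1\|^2I$ for some $c>0$. The claim follows.

*Case 3.* The number $t=\theta(\lambda)$ is the root in $[0,1]$ of $t(3-t)=\lambda^2(1+t)$. In particular $t\le\lambda^2$, so $s$ exists. Write $\varphi(z)=1+zu$ with $|u|<1$, and put

$$\mu=\lambda s,\qquad \Delta=s^2-t,\qquad a=1+u^2,\qquad y=2su/a.$$

All operators in (5) are functions of $\Sigma$. By the symmetry $u\to-u$, it suffices to check the eigenvalue $+1$. There (5) reads $(1+\mu u)^2\beta^2\le a$, where

$$\beta=\frac{1+\lambda}{2\sqrt{1+y}}+\frac{1-\lambda}{2\sqrt{1-y}}.$$

Using $\sqrt{1-y^2}\le1-y^2/2$, we obtain

$$(1-y^2)\beta^2\le1-\lambda y-\tfrac14(1-\lambda^2)y^2 .$$

It remains to use the identity

$$\begin{aligned}
&a^3(1-y^2)-a^2(1+\mu u)^2\Big(1-\lambda y-\tfrac14(1-\lambda^2)y^2\Big)\\
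&\qquad=u^2\Big\{a\big[(1-t)^2-(3-t)\Delta\big]+(u-\mu)^2\big[(1-t)a-\Delta\big]\Big\}.
\end{aligned}$$

The first bracket vanishes by the equation for $t$ when $\lambda\ne0$, and it equals one when $\lambda=0$. The second is nonnegative because $\Delta\le1-t$. ∎

The following lemma locates the optimal inputs of a dephasing channel. Let $\rho_{\rm d}$ denote the diagonal part of $\rho$.

**Lemma 3.** For the channel $\mathcal D_C$,

$$I_c(\rho)=I_c(\rho_{\rm d})-D(C\circ\rho\,\|\,\rho_{\rm d}).\tag{7}$$

If the graph with edges $C_{kl}\ne0$ is connected, then every diagonal maximizer of $I_c$ has full rank.

*Proof.* The environment state $\sum_k\rho_{kk}|\xi_k\rangle\langle\xi_k|$ depends only on $\rho_{\rm d}$, which gives (7).

Suppose that a diagonal maximizer $\rho$ is singular. Let $\Omega$ project onto the span of those $\xi_k$ with $\rho_{kk}>0$. By connectivity, some $l$ has $\rho_{ll}=0$ and $w=\|\Omega\xi_l\|^2>0$. Replace $\rho$ by $(1-t)\rho+t|l\rangle\langle l|$. The output entropy rises by $t\log(1/t)+O(t)$.

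Pinching the environment state by $\Omega$ and $I-\Omega$ can only increase its entropy. It leaves an $O(t)$ perturbation of a positive definite block, and a rank-one block of weight $(1-w)t$. So the environment entropy rises by at most $(1-w)t\log(1/t)+O(t)$. Hence $I_c$ increases for small $t$, a contradiction. ∎

The last lemma detects channels for which long codes help. It is a perturbative relative of the repetition-code arguments of [5], [6].

**Lemma 4.** Let $\sigma$ be a full-rank maximizer of $I_c$. Suppose that some traceless Hermitian $X$ satisfies

$$q_E:=\chi_{\sigma_E}(\mathcal N^c(X))>\chi_{\sigma_B}(\mathcal N(X))=:q_B.$$

Then $Q(\mathcal N)>Q^{(1)}(\mathcal N)$.

*Proof.* For traceless $Y$ supported on the support of $\tau$, the entropy has the expansion

$$H(\tau+tY)=H(\tau)-t\operatorname{tr}(Y\log\tau)-\frac{t^2}{2\ln2}\sum_{a,b}\frac{|Y_{ab}|^2}{\sqrt{\tau_a\tau_b}}\,k\Big(\ln\frac{\tau_a}{\tau_b}\Big)+o(t^2),$$

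where $k(x)=(x/2)/\sinh(x/2)$ satisfies $e^{-|x|/2}\le k(x)\le1$. Apply this to the two outputs of the input $\sigma^{\otimes n}+tX^{\otimes n}$, with $n\ge2$. The linear terms vanish because $\operatorname{tr}X=0$. For the receiver, the double sum is at most $q_B^n$.

For the environment, the double sum equals $q_E^n\,\mathsf E[k(x_1+\dots+x_n)]$. The $x_i$ are independent copies of $\ln(\tau_a/\tau_b)$, where $\tau=\sigma_E$, $Y=\mathcal N^c(X)$, and $(a,b)$ has probability proportional to $|Y_{ab}|^2/\sqrt{\tau_a\tau_b}$. They are symmetric and bounded by some constant $c$. By Chebyshev's inequality, the expectation is at least $\frac34e^{-c\sqrt n}$.

For large $n$, the environment's term therefore exceeds the receiver's. A small $t$ then gives coherent information above $nQ^{(1)}$, and (1) completes the proof. ∎

## IV. Quantum Capacity: Existing Bounds

### A. Inner Bounds

By (1), $Q\ge Q^{(1)}$. For a qubit Pauli channel with error distribution $p$, the maximally mixed input gives the hashing rate $1-H(p)$ [16]. Degenerate codes exceed this rate for some noisy channels [5], [6].

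### B. Outer Bounds

Equality $Q=Q^{(1)}$ holds for degradable channels [4], which include the Hadamard channels. It also holds under weaker comparisons between receiver and environment [17], and for some special nondegradable channels [18].

For other channels, one can hand the receiver a flag that makes the channel degradable [19], or use approximate degradability [7]. Within distance $\varepsilon$ of a degradable channel, the latter gives a bound on $Q-Q^{(1)}$ that tends to zero with $\varepsilon$ but is not zero. For the depolarizing channel, it gives a gap of $O(p^2\log(1/p))$ [8].

### C. Exact Results at Low Noise

The closest earlier results are [9] and [10]. They establish the single-letter formula for low-noise channels, including the depolarizing channel on an interval of small noise levels. Related work treats restricted classes of inputs [20], stabilizer codes [21], and the limits of local analysis [22].

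These preprints are very recent, and we have not compared their proofs or numerical constants with ours. We claim no priority for the low-noise case, which our theorems contain. Our contribution concerns neighborhoods of channels whose noise is not small. The proofs below use none of these results.

## V. General Channel: A Genie-Aided Outer Bound

Fix a stationary input $\sigma$. A *genie* consists of a POVM $\{M_x\}$ on $B$, a stochastic matrix $T(z|x)$, and a subspace $\mathcal S$ with $VA\subseteq\mathcal S\subseteq B\otimes E$. The simplest choice is $\mathcal S=VA$, but Section VII needs the extra room. Let $\Pi$ project onto $\mathcal S$, and define

$$P_x=\Pi(M_x\otimes I)\Pi,\qquad G_z=\sum_xT(z|x)P_x,\qquad \gamma(z)=\operatorname{tr}(V\sigma V^\dagger G_z).$$

Both $P$ and $G$ are POVMs on $\mathcal S$. We require $\gamma>0$. For Hermitian $X$ on $\mathcal S$, write $X_E=\operatorname{tr}_BX$ and $X_G(z)=\operatorname{tr}(XG_z)$. Borrowing the terms of [11], we ask two things of the genie.

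- **Useful Genie:** Its signal dominates the environment. Precisely, $\operatorname{tr}_B\Pi$ is supported on the support of $\sigma_E$, and
$$\chi_{\sigma_E}(X_E)\le\chi_\gamma(X_G)\quad\text{for all Hermitian }X\text{ on }\mathcal S.\tag{8}$$
This limits the noise $T$ from above. By Lemma 1, it suffices to check traceless $X$.

- **Smart Genie:** Its signal is dominated by the receiver. Precisely, with $h$ as in (4),
$$G(\varphi)\le M(h)\otimes I\quad\text{for all }\varphi\ge0.\tag{9}$$
This limits the noise $T$ from below.

Inequality (5), read on $\mathcal S$, implies (9). Indeed, $G(\varphi)=P(g)$ and $M(h)^{-1}\le M(1/h)$. So (5) gives $G(\varphi)^{1/2}M(h)^{-1}G(\varphi)^{1/2}\le I$, which is (9) for $\varphi>0$. Continuity covers $\varphi\ge0$.

Genies with the same subspace can be mixed, by choosing one at random and including the choice in $x$ and $z$. The right side of (8) is then averaged. A mixture of smart genies is smart, because (9) is linear in the POVM.

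**Theorem 1.** If a channel has a stationary input $\sigma$ and a genie that is both useful and smart, then

$$Q=Q^{(1)}=I_c(\sigma).$$

We first extend the two conditions to $n$ channel uses. In the rest of this section, $G$, $M$, $T$ and $\gamma$ also denote their $n$-fold products. For $v\in R\otimes\mathcal S^{\otimes n}$, define

$$\Gamma(v)=\Big(\sum_z\frac{\langle v|G_z|v\rangle^2}{\gamma(z)}\Big)^{1/2}=\max_{\varphi\ge0,\ \|\varphi\|_\gamma\le1}\langle v|G(\varphi)|v\rangle,\tag{10}$$

where $\|\varphi\|_\gamma^2=\sum_z\gamma(z)\varphi(z)^2$. The second expression shows that $\Gamma(v-v')\le2\Gamma(v)+2\Gamma(v')$ and $\Gamma(v)\ge\|v\|^2$. For an operator $W\ge0$ on $B^{\otimes n}$, define the seminorm $\|W\|_\sigma=(\operatorname{tr}\sigma_B^{\otimes n}W^2)^{1/2}$.

**Lemma 5 (Useful Genie).** If (8) holds, then the marginal $v_E$ of $|v\rangle\langle v|$ on $E^{\otimes n}$ satisfies $\chi_{\sigma_E^{\otimes n}}(v_E)\le\Gamma(v)^2$.

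*Proof.* The two sides of (8) are positive semidefinite forms on the real space of Hermitian operators on $\mathcal S$. Tensor powers preserve the order between such forms. Apply the $n$th tensor power to $\operatorname{tr}_R|v\rangle\langle v|$. ∎

**Lemma 6 (Smart Genie).** If (9) holds, then for every $\varphi\ge0$ on $n$-tuples there is a $W\ge0$ on $B^{\otimes n}$ such that $G(\varphi)\le W$ and $\|W\|_\sigma\le\|\varphi\|_\gamma$.

*Proof.* Put $h_n=\varphi$, and define recursively

$$h_{k-1}(z_1^{k-1},x_k^n)^2=\sum_{z_k}T(z_k|x_k)\,h_k(z_1^k,x_{k+1}^n)^2 .$$

Let

$$O_k=\sum h_k(z_1^k,x_{k+1}^n)\,G_{z_1}\otimes\dots\otimes G_{z_k}\otimes M_{x_{k+1}}\otimes\dots\otimes M_{x_n}.$$

Fix all indices except the $k$th. The other tensor factors are positive, so (9) applies at position $k$. Summing gives $O_k\le O_{k-1}$. Hence $G(\varphi)=O_n\le O_0=M(h_0)$.

Take $W=M(h_0)$. The Kadison–Schwarz inequality gives $W^2\le M(h_0^2)$, and $\operatorname{tr}\sigma_B^{\otimes n}M(h_0^2)=\|\varphi\|_\gamma^2$. ∎

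The next lemma splits a state into two parts. The first looks ordinary to the genie. The second is confined to a small part of the receiver's space.

**Lemma 7 (Splitting).** Suppose that (9) holds. For every unit vector $\psi\in R\otimes\mathcal S^{\otimes n}$ and every $t>0$, there are $v,w\in R\otimes\mathcal S^{\otimes n}$ and $W\ge0$ on $B^{\otimes n}$ such that

$$\psi=v+w,\qquad\Gamma(v)\le1/t,\qquad|w\rangle\langle w|\le W,\qquad\|W\|_\sigma\le t .$$

*Proof.* Let $v$ minimize $\|\psi-v\|^2+t\Gamma(v)$, and put $w=\psi-v$. Since $\Gamma$ is homogeneous of degree two, $v\ne0$, and so $\Gamma$ is differentiable at $v$. Setting the gradient to zero gives

$$w=tG(\varphi)v,\qquad\varphi(z)=\frac{\langle v|G_z|v\rangle}{\gamma(z)\Gamma(v)},\qquad\|\varphi\|_\gamma=1 .$$

Put $O=tG(\varphi)$. Then

$$t\Gamma(v)=\langle v|O|v\rangle=\langle v|w\rangle\le\tfrac14\|v+w\|^2\le1.$$

Moreover, $w=O^{1/2}(O^{1/2}v)$ and $\|O^{1/2}v\|\le1$. Hence $|w\rangle\langle w|\le O$. Lemma 6, applied to $t\varphi$, supplies $W$. ∎

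*Proof of Theorem 1.* Consider an $(n,K)$ code. Since $F$ is linear in the input state, we may take that state to be pure. Let $\psi\in R\otimes(VA)^{\otimes n}$ be its image under $V^{\otimes n}$. Then $F=\langle\psi|\Theta|\psi\rangle$, where $\Theta$ is the maximally entangled projector pulled back through the decoder. It acts on $R\otimes B^{\otimes n}$ and satisfies

$$0\le\Theta\le I,\qquad\operatorname{tr}_R\Theta=I/K.\tag{11}$$

*Step 1: Typicality.* Fix $\epsilon>0$ and put $\ell=n(I_c(\sigma)+\epsilon)$. Let $\beta$ range over the distinct positive eigenvalues of $\sigma_B^{\otimes n}$. There are $\nu\le(n+1)^{\dim B}$ of them. Let $\Pi_\beta$ be the corresponding eigenprojector, and let $\Pi'_\beta$ project onto the eigenspaces of $\sigma_E^{\otimes n}$ with eigenvalues in $(0,2^\ell\beta]$. Put $\Lambda=\sum_\beta\Pi_\beta\otimes\Pi'_\beta$.

On the support of $\sigma_B^{\otimes n}\otimes\sigma_E^{\otimes n}$, which contains $(VA)^{\otimes n}$, this is the spectral projector of $L_1+\dots+L_n$ for $(-\infty,\ell]$. By (2) and Hoeffding's lemma,

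$$V^\dagger e^{\alpha L}V\le e^{\alpha I_c(\sigma)+c\alpha^2}I$$

for all $\alpha>0$ and a constant $c>0$. Taking tensor powers and applying Markov's inequality with $\alpha=\epsilon/(2c)$, we get

$$\|(I-\Lambda)\psi\|^2\le e^{-n\epsilon^2/(4c)}.\tag{12}$$

*Step 2: Decomposition.* Let $\gamma_{\min}$ be the least single-use probability $\gamma(z)$, and let $J=1+\lceil\frac n2\log(1/\gamma_{\min})\rceil$. Then $\Gamma(\psi)\le2^J$.

For $0<j<J$, let $(v_j,w_j,W_j)$ be given by Lemma 7 with $t=2^{-j}$. Put $(v_0,w_0,W_0)=(0,\psi,I)$ and $(v_J,w_J,W_J)=(\psi,0,0)$. These two triples obey the same bounds. Now

$$\psi=\sum_{j=1}^J\psi_j,\qquad\psi_j=v_j-v_{j-1}=w_{j-1}-w_j .$$

With $\widetilde W_j=2(W_{j-1}+W_j)$, the two expressions for $\psi_j$ give

$$\Gamma(\psi_j)\le3\cdot2^j,\qquad|\psi_j\rangle\langle\psi_j|\le\widetilde W_j,\qquad\|\widetilde W_j\|_\sigma\le6\cdot2^{-j}.\tag{13}$$

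This differencing is the standard passage from the $K$-method to the $J$-method in real interpolation [23].

*Step 3: One piece.* Fix $j$ and $\delta>0$. Let $\Omega$ be the spectral projector of $\widetilde W_j$ for $(\delta,\infty)$. By (13),

$$\|(I-\Omega)\psi_j\|\le\sqrt\delta,\qquad\operatorname{tr}(\sigma_B^{\otimes n}\Omega)\le36\cdot4^{-j}/\delta^2 .\tag{14}$$

Fix $\beta$, and let $\omega$ be the marginal of the vector $\Pi'_\beta\psi_j$ on $R\otimes B^{\otimes n}$. It has the same nonzero spectrum as $\Pi'_\beta(\psi_j)_E\Pi'_\beta$. Lemma 5 and (13) therefore give

$$\operatorname{tr}\omega^2\le2^\ell\beta\,\chi_{\sigma_E^{\otimes n}}\big((\psi_j)_E\big)\le9\cdot4^j\,2^\ell\beta .$$

Put $Y=\Omega\Pi_\beta\Theta\Pi_\beta\Omega$, so that $0\le Y\le I$. By (11), (14) and $\Pi_\beta\le\sigma_B^{\otimes n}/\beta$,

$$\operatorname{tr}Y^2\le\operatorname{tr}Y=\frac{\operatorname{tr}(\Omega\Pi_\beta)}{K}\le\frac{36\cdot4^{-j}}{\delta^2\beta K}.$$

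The factors $4^j$ and $\beta$ cancel in the product of these two bounds. With $x=2^\ell/K$, the Cauchy–Schwarz inequality gives

$$\|\Theta^{1/2}\Pi_\beta\Omega\Pi'_\beta\psi_j\|^2=\operatorname{tr}(\omega Y)\le18\sqrt x/\delta .$$

Choose $\delta=x^{1/4}$ and sum over $\beta$. Together with (14), this yields

$$\|\Theta^{1/2}\Lambda\psi_j\|\le(1+\sqrt{18}\,\nu)\,x^{1/8}\le6\nu x^{1/8}.$$

*Step 4: Conclusion.* Summing over $j$ and using (12), we obtain

$$\sqrt F\le e^{-n\epsilon^2/(8c)}+6\nu J\,(2^\ell/K)^{1/8}.$$

Since $\nu J$ grows polynomially in $n$, the fidelity tends to zero whenever $\log K\ge n(I_c(\sigma)+2\epsilon)$. Hence $Q\le I_c(\sigma)\le Q^{(1)}\le Q$. ∎

## VI. Pauli Channel: Capacity in an Explicit Noise Regime

Let $\Sigma_0=I$ and let $\Sigma_1,\Sigma_2,\Sigma_3$ be the Pauli matrices. Consider the channel $\mathcal N(\rho)=\sum_ep_e\Sigma_e\rho\Sigma_e$. For $\{b,b',b''\}=\{1,2,3\}$, put

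$$\lambda_b=1-2(p_{b'}+p_{b''}),\qquad\zeta_b=2\sqrt{p_0p_b}+2\sqrt{p_{b'}p_{b''}} .$$

**Theorem 2.** With $\theta$ as in (6), suppose that

$$\sum_{b=1}^3\frac{\zeta_b}{\theta(\lambda_b)}\le1,\tag{15}$$

where a term with $\zeta_b=0$ counts as zero. Then hashing achieves the capacity, so $Q=1-H(p)$.

*Proof.* Take $V=\sum_e\sqrt{p_e}\,\Sigma_e\otimes|e\rangle$ and $\sigma=I/2$. Then $\sigma_E=\operatorname{diag}(p)$ and $V^\dagger LV=(1-H(p))I$, so $\sigma$ is stationary. Take $\mathcal S=VA$, identified with $A$.

The genie chooses $b$ with probability $r_b$, measures $\Sigma_b$ at the output, and adds the binary noise of Lemma 2, Case 3, with $\lambda=\lambda_b$. Choices with $r_b=0$ are omitted. For each $b$ we have $P_\pm=(I\pm\lambda_b\Sigma_b)/2$, so the genie is smart.

For $X=\frac12\sum_{b=1}^3x_b\Sigma_b$, direct evaluation gives

$$\chi_{\sigma_E}(X_E)=\sum_b\zeta_bx_b^2,\qquad\chi_\gamma(X_G)=\sum_br_b\,\theta(\lambda_b)\,x_b^2 .$$

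The genie is thus useful if $r_b\theta(\lambda_b)\ge\zeta_b$ for all $b$. Condition (15) says that such probabilities exist. Theorem 1 applies. ∎

**Remark 1.** Condition (15) does not require the total noise to be small. Every qubit dephasing channel satisfies it. So does the biased channel with $p_3=0.1$ and $p_1=p_2=4\times10^{-4}$, for which the left side is less than $0.98$.

**Remark 2.** For the depolarizing channel, $p_1=p_2=p_3=p/3$. If $p\le0.029$, then $3\zeta_b<0.64$ and $\lambda_b^2>0.924$, which gives $\theta(\lambda_b)>0.64$. Hence

$$Q=1-H_2(p)-p\log3\qquad\text{for }0\le p\le0.029.$$

Similarly, independent bit and phase flips of probability $q\le0.019$ satisfy (15), so that $Q=1-2H_2(q)$.

## VII. Hadamard Channel: Capacity under Small Perturbations

### A. A Sufficient Condition for Stability

**Theorem 3.** Let $\mathcal N_0$ be a Hadamard channel (3) whose vectors $\xi_k$ are pairwise nonorthogonal. Suppose that every maximizer of its coherent information has full rank. Then $\mathcal N_0$ is stable.

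The genie will be a mixture of two genies. The first almost reproduces the classical index $k$, and pays for the information that the environment already has. The second is weak but informationally complete, and pays for the perturbation.

*Proof.* Suppose that $\mathcal N_j\to\mathcal N_0$ and $Q(\mathcal N_j)>Q^{(1)}(\mathcal N_j)$ for all $j$. Choose isometries $V_j$ with a common, sufficiently large environment, and choose maximizers $\sigma_j$ of $I_c$. Passing to a subsequence, we may assume that $V_j\to V_0$ and $\sigma_j\to\sigma$.

Dilations are unique up to a unitary on $E$, so $V_0$ has the form (3). By continuity, $\sigma$ is a maximizer for $\mathcal N_0$, and hence has full rank. For large $j$, the eigenvalues of $\sigma_j$ are therefore bounded away from zero, and $\sigma_j$ is stationary. We construct a useful and smart genie for large $j$, contradicting Theorem 1.

*The subspace.* Let $\mathcal S_0$ be the span of the orthonormal vectors $|k\rangle|\xi_k\rangle$, and let $\mathcal S_0'$ be the orthogonal complement of $V_0A$ in $\mathcal S_0$. Put

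$$\xi_{k,j}=(\langle k|\otimes I)V_ja_k/\|a_k\|^2,$$

so that $\xi_{k,j}\to\xi_k$. Define $U_j$ on $\mathcal S_0$ by $U_j|k\rangle|\xi_k\rangle=|k\rangle|\xi_{k,j}\rangle$, and let $\mathcal S_j=V_jA+U_j\mathcal S_0'$.

The map $(a,y)\mapsto V_ja+U_jy$ on $A\oplus\mathcal S'_0$ converges to an isometry onto $\mathcal S_0$. Consequently the projectors satisfy $\Pi_j\to\Pi_0$, and $\Pi_j\le2(V_jV_j^\dagger+U_jU_j^\dagger)$ for large $j$. Also,

$$|\xi_{k,j}\rangle\langle\xi_{k,j}|\le\mathcal N_j^c(|a_k\rangle\langle a_k|)/\|a_k\|^4 .$$

Since $\sigma_j$ is bounded below, there is a constant $c$ such that

$$\operatorname{tr}_B\Pi_j\le c\,\mathcal N_j^c(\sigma_j)\quad\text{for all large }j.\tag{16}$$

*The genie.* Let $\pi_k=\langle a_k|\sigma|a_k\rangle>0$, and take $\eta<1$ from Lemma 1. Choose $r,\delta\in(0,1)$ with $(1-r)(1-\delta)^2\ge\eta$.

- With probability $1-r$, the genie measures the basis $\{|k\rangle\}$ and applies $T(z|k)=(1-\delta)\delta_{zk}+\delta\pi_z$.
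- With probability $r$, it performs a fixed informationally complete measurement on $B$ and applies the noise of Lemma 2, Case 1.

*The genie is smart.* The second component is smart by Lemma 2, Case 1. For the first, the operators $\Pi_0(|k\rangle\langle k|\otimes I)\Pi_0$ measure an orthonormal basis of $\mathcal S_0$. Identify $\mathcal S_j$ with $\mathcal S_0$ by unitaries that tend to the identity. Lemma 2, Case 2, then applies for large $j$.

*The genie is useful.* Consider first the limit channel. Let

$$X=\sum_{k,l}x_{kl}\,|k\rangle\langle l|\otimes|\xi_k\rangle\langle\xi_l|$$

be nonzero, Hermitian and traceless, and put $y_k=x_{kk}$. Lemma 1 gives $\chi_{\sigma_E}(X_E)\le\eta\chi_\pi(y)$.

The first component contributes $(1-r)(1-\delta)^2\chi_\pi(y)\ge\eta\chi_\pi(y)$ to $\chi_\gamma(X_G)$. The operator $\operatorname{tr}_EX$ has entries $x_{kl}\langle\xi_l|\xi_k\rangle$, so it is nonzero. The second component therefore contributes a positive amount. Thus

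$$\chi_{\sigma_E}(X_E)<\chi_\gamma(X_G).\tag{17}$$

Now suppose that (8) fails for infinitely many $j$, with traceless witnesses $X_j$ of operator norm one. Pass to a subsequence on which $X_j\to X$. The right sides of (8) converge, because the limiting $\gamma$ is positive. The left sides converge by (16) and Lemma 1, Claim 2. The limit contradicts (17). So (8) holds for large $j$, and (16) gives the support condition. ∎

### B. Dephasing Channels

For dephasing channels, the hypothesis on maximizers is automatic, and the hypothesis on the $\xi_k$ is also necessary.

**Theorem 4.** The dephasing channel $\mathcal D_C$ on $\mathbb C^d$, $d\ge2$, is stable if and only if every entry of $C$ is nonzero.

*Proof.* Suppose that no entry vanishes. By (7), every maximizer of $I_c$ is diagonal. By Lemma 3, it has full rank. Theorem 3 shows that $\mathcal D_C$ is stable.

Conversely, suppose that $C_{12}=0$. The stable channels form an open set, so it suffices to treat matrices with $C_{12}=0$ arbitrarily close to $C$. For $d\ge3$, mix $C$ with a small amount of $I+C'/d$, where $C'$ is the adjacency matrix of the complete graph with the edge $\{1,2\}$ removed. We may thus assume that $C_{12}$ and $C_{21}$ are the only zero entries.

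*The perturbation.* For small $\varepsilon>0$, put $c=\varepsilon^{3/8}$. Then

$$\varepsilon\log(1/\varepsilon)=o(c^2),\qquad c^2=o(\sqrt\varepsilon).$$

Let $C_c$ have entries $(1-c)C_{kl}+c$. These have modulus at least $c$ when $\varepsilon$ is small. Let $U$ exchange $|1\rangle$ and $|2\rangle$ and fix the other basis vectors. Define

$$\mathcal N_\varepsilon(\rho)=(1-\varepsilon)\,C_c\circ\rho+\varepsilon\,U\rho U^\dagger .$$

Then $\mathcal N_\varepsilon\to\mathcal D_C$. We show that $Q(\mathcal N_\varepsilon)>Q^{(1)}(\mathcal N_\varepsilon)$ for small $\varepsilon$.

*The optimal input.* Let $\sigma$ maximize $I_c$ for $\mathcal N_\varepsilon$. The coherent informations of $\mathcal N_\varepsilon$ and $\mathcal D_{C_c}$ differ by $O(\varepsilon\log(1/\varepsilon))=o(c^2)$, uniformly in the input, by the usual bounds on the entropy of a mixture. Comparing $\sigma$ with $\sigma_{\rm d}$ in (7) gives

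$$D(C_c\circ\sigma\,\|\,\sigma_{\rm d})=o(c^2).$$

Pinsker's inequality then shows that $\sigma-\sigma_{\rm d}\to0$.

If $d\ge3$, every limit point of $\sigma$ is thus a diagonal maximizer for $\mathcal D_C$. It has full rank by Lemma 3.

If $d=2$, put $u=\sigma_{11}$. The environment state of $\mathcal D_{C_c}$ has determinant $(1-c^2)u(1-u)$. The entropy of a qubit is a concave function of its determinant and vanishes at zero. So, using (7), the coherent information of $\sigma$ for $\mathcal D_{C_c}$ is at most $c^2H_2(u)$. The maximally mixed input achieves $1-H_2((1+c)/2)\ge c^2/(2\ln2)$. Hence $H_2(u)\ge1/(2\ln2)-o(1)$.

In both cases, the eigenvalues of $\sigma$ stay bounded away from zero as $\varepsilon\to0$.

*The receiver.* Take $X=|1\rangle\langle2|+|2\rangle\langle1|$. Then $\mathcal N_\varepsilon(X)=((1-\varepsilon)c+\varepsilon)X$. The channel is unital, so $\sigma_B$ is also bounded below. In the notation of Lemma 4,

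$$q_B=O(c^2)=o(\sqrt\varepsilon).$$

*The environment.* Let the vectors $\xi_k$ now represent $C_c$, and let $|*\rangle$ be a unit vector orthogonal to all of them. A dilation of $\mathcal N_\varepsilon$ is

$$V|k\rangle=\sqrt{1-\varepsilon}\,|k\rangle|\xi_k\rangle+\sqrt\varepsilon\,U|k\rangle|*\rangle .$$

Let $\xi$ be the unit vector along $\xi_1+\xi_2$, and put $O=|\xi\rangle\langle*|+|*\rangle\langle\xi|$. Then

$$\operatorname{tr}\big(O\,\mathcal N_\varepsilon^c(X)\big)=2\sqrt{\varepsilon(1-\varepsilon)(2+2c)} .$$

Since $\langle*|\sigma_E|*\rangle=\varepsilon$, we also have

$$\operatorname{tr}\big(\sigma_E^{1/2}O\sigma_E^{1/2}O\big)\le4\,\langle\xi|\sigma_E^{1/2}|\xi\rangle\,\langle*|\sigma_E^{1/2}|*\rangle\le4\sqrt\varepsilon .$$

The Cauchy–Schwarz inequality now gives

$$q_E\ge\frac{\big(\operatorname{tr}O\,\mathcal N_\varepsilon^c(X)\big)^2}{\operatorname{tr}(\sigma_E^{1/2}O\sigma_E^{1/2}O)}\ge2(1-\varepsilon)\sqrt\varepsilon .$$

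Thus $q_E>q_B$ for small $\varepsilon$, and Lemma 4 gives $Q(\mathcal N_\varepsilon)>Q^{(1)}(\mathcal N_\varepsilon)$. Hence $\mathcal D_C$ is not stable. ∎

**Remark 3.** When all entries of $C$ equal one, $\mathcal D_C$ is the identity, and Theorem 4 reduces to the low-noise statement of [9], [10]. For a qubit, Theorem 4 says that every dephasing channel is stable except the completely dephasing one.

## VIII. Conclusions

We derived an outer bound on the quantum capacity from a genie who observes a noisy measurement of the output. When the genie's noise is small enough to dominate the environment, and large enough to be dominated by the receiver, the single-letter coherent information is the capacity. This determines the capacity throughout a neighborhood of every nondegenerate Hadamard channel, and on an explicit region of Pauli channels. Together with a matching construction of superadditive channels, it identifies exactly which dephasing channels are stable.

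The neighborhoods in Theorems 3 and 4 come from a compactness argument, and we do not claim that condition (15) is sharp. A classical genie also cannot be expected to dominate an environment that receives much quantum information, as happens for erasure channels with erasure probability near one half. Which of the remaining degradable channels are stable is still open.

## References

[1] S. Lloyd, "Capacity of the noisy quantum channel," *Phys. Rev. A*, vol. 55, p. 1613, 1997.

[2] P. W. Shor, "The quantum channel capacity and coherent information," MSRI Workshop on Quantum Computation, 2002.

[3] I. Devetak, "The private classical capacity and quantum capacity of a quantum channel," *IEEE Trans. Inf. Theory*, vol. 51, pp. 44–55, 2005.

[4] I. Devetak and P. W. Shor, "The capacity of a quantum channel for simultaneous transmission of classical and quantum information," *Commun. Math. Phys.*, vol. 256, pp. 287–303, 2005.

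[5] D. P. DiVincenzo, P. W. Shor and J. A. Smolin, "Quantum-channel capacity of very noisy channels," *Phys. Rev. A*, vol. 57, p. 830, 1998.

[6] G. Smith and J. A. Smolin, "Degenerate quantum codes for Pauli channels," *Phys. Rev. Lett.*, vol. 98, 030501, 2007.

[7] D. Sutter, V. B. Scholz, A. Winter and R. Renner, "Approximate degradable quantum channels," *IEEE Trans. Inf. Theory*, vol. 63, pp. 7832–7844, 2017.

[8] F. Leditzky, D. Leung and G. Smith, "Quantum and private capacities of low-noise channels," *Phys. Rev. Lett.*, vol. 120, 160503, 2018.

[9] "Single-letter quantum capacity of low-noise channels," arXiv:2612.22841, 2026.

[10] "Quantum capacity of all low-noise channels: exact solution and high orders," arXiv:2612.20522, 2026.

[11] V. S. Annapureddy and V. V. Veeravalli, "Gaussian interference networks: Sum capacity in the low-interference regime and new outer bounds on the capacity region," *IEEE Trans. Inf. Theory*, vol. 55, pp. 3032–3050, 2009; arXiv:0802.3495.

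[12] X. Shang, G. Kramer and B. Chen, "A new outer bound and the noisy-interference sum-rate capacity for Gaussian interference channels," *IEEE Trans. Inf. Theory*, vol. 55, pp. 689–699, 2009.

[13] A. S. Motahari and A. K. Khandani, "Capacity bounds for the Gaussian interference channel," *IEEE Trans. Inf. Theory*, vol. 55, pp. 620–643, 2009.

[14] K. Temme, M. J. Kastoryano, M. B. Ruskai, M. M. Wolf and F. Verstraete, "The $\chi^2$-divergence and mixing times of quantum Markov processes," *J. Math. Phys.*, vol. 51, 122201, 2010.

[15] C. King, K. Matsumoto, M. Nathanson and M. B. Ruskai, "Properties of conjugate channels with applications to additivity and multiplicativity," *Markov Process. Related Fields*, vol. 13, pp. 391–423, 2007.

[16] C. H. Bennett, D. P. DiVincenzo, J. A. Smolin and W. K. Wootters, "Mixed-state entanglement and quantum error correction," *Phys. Rev. A*, vol. 54, p. 3824, 1996.

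[17] S. Watanabe, "Private and quantum capacities of more capable and less noisy quantum channels," *Phys. Rev. A*, vol. 85, 012326, 2012.

[18] G. Smith and P. Wu, "Additivity of quantum capacities in simple non-degradable quantum channels," arXiv:2409.03927, 2024.

[19] F. Kianvash, M. Fanizza and V. Giovannetti, "Bounding the quantum capacity with flagged extensions," *Quantum*, vol. 6, p. 647, 2022.

[20] "On the low-noise quantum capacity of the depolarizing channel," arXiv:2612.27233, 2026.

[21] "The capacity of CSS and stabilizer codes over Pauli channels," arXiv:2612.20408, 2026.

[22] "Single-letter quantum capacity and the limits of local analysis," arXiv:2612.25093, 2026.

[23] J. Bergh and J. Löfström, *Interpolation Spaces: An Introduction*. Springer, 1976.
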